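\documentclass[reprint,amsmath,amssymb,aps,prx]{revtex4-2}
\usepackage{hyperref}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Absence of Anderson Localization on the Hyperbolic Plane\\ at Weak Disorder or High Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Negative curvature cuts off the weak-localization correction in two dimensions, but a finite first correction does not tell us whether the exact eigenstates are extended. Here we prove that they are, for a particle on the hyperbolic plane which scatters from independent bounded impurities of random shape. If the potential is below a universal multiple of the curvature energy, the entire spectrum is purely absolutely continuous, and there is no mobility edge. For stronger disorder the same holds above a finite energy, however small the curvature. The proof is nonperturbative. It combines a geometric limit on how fast a wave can decay with an entropy argument that controls rare resonances. The method also applies to the standard Anderson model on the hyperbolic square lattices $\{4,q\}$, for any density of site energies with small enough support. It gives an interval of purely absolutely continuous spectrum for every $q\ge5$, and covers the whole spectrum for $q\ge13$.
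\end{abstract}

\maketitle

Whether a quantum particle can escape from a random environment depends on the geometry of the space it moves in~\cite{Anderson}. On a flat surface, scaling theory predicts that arbitrarily weak potential disorder localizes every state~\cite{Abrahams}. A proof of pure point spectrum on the square lattice has recently been reported, together with one of extended states in three and more dimensions~\cite{OpenAI}.

Curtis, Narang, and Galitski observed that curvature changes this picture~\cite{Curtis}. On a hyperbolic surface with radius of curvature $R$, the Cooperon is cut off at the time needed to diffuse a distance $R$. The leading quantum correction to the conductivity is then finite, which led them to suggest that localization requires a nonzero disorder strength. Their argument has been extended to other transient surfaces~\cite{Shou}. It is supported by numerics on hyperbolic lattices~\cite{Chen,Li} and by a sigma-model analysis~\cite{Altland}.

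Proofs have so far been confined to graphs. On trees, exact recursion relations yield extended states at weak disorder~\cite{Klein,AW,Drogin}. The closest result to ours is that of Becker and Oltman for the $\{4,5\}$ lattice~\cite{Becker}. For a broad class of bounded densities they find purely absolutely continuous spectrum on a set of energies of positive measure, and for distributions close to a Cauchy law they find it on intervals. We know of no such theorem for the hyperbolic plane itself; the lack of a corresponding theory is noted in Ref.~\cite{Hippi}.

Here we supply one. The physical picture is the resonant delocalization of Aizenman and Warzel~\cite{AW}. In a weak potential, a wave on the hyperbolic plane cannot decay on average much faster than $e^{-r/2R}$, while the number of impurities at distance $r$ grows as $e^{r/R}$. A localized state would therefore have infinitely many partners with which to hybridize. This count serves only as motivation, and the proof below does not rely on it.

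We use units with $R=\hbar^2/2m=1$ and study
\begin{equation}
H=H_0+V,\qquad H_0=-\nabla^2-\tfrac14
\end{equation}
on $L^2(\HH)$. The spectrum of $H_0$ is $[0,\infty)$. Let $\Gamma$ be a discrete group of isometries whose fundamental domain is a bounded open polygon $\cD$. Each tile $\gamma\cD$ carries one impurity,
\begin{equation}
\label{eq:model}
V(x)=\sum_{\gamma\in\Gamma}\Big[W_\gamma+\sum_{m\ge1}\xi_{\gamma m}u_m\Big](\gamma^{-1}x).
\end{equation}
The functions $W_\gamma$ and $u_m$ are real and vanish outside a bounded open set $B\supseteq\cD$. The $W_\gamma$ are independent copies of an arbitrary uniformly bounded random function, which may be zero. The $\xi_{\gamma m}$ are independent of these and of each other, with a common density on $[-1,1]$ that is bounded above and away from zero. The fixed shapes $u_m$ span a dense subspace of $L^2(B)$, with $\sum_m\|u_m\|_\infty<\infty$ and $u_1>0$ on $B$. Thus every detail of an impurity's shape fluctuates, although it may do so arbitrarily weakly. Let $\lambda$ be a nonrandom bound on $|V|$, and write $E_\pm=\max(\pm E,0)$.

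Our main result is the following. \emph{There is a universal constant $c>0$ such that, with probability one, $H$ has neither eigenvalues nor singular continuous spectrum in}
\begin{equation}
\label{eq:main}
I=\big\{E:\ \lambda+E_-<c\,(1+E_+)^{1/5}\big\}.
\end{equation}
\emph{In particular, the entire spectrum is purely absolutely continuous if $\lambda<c/2$. For every $\lambda$, the spectrum above $(\lambda/c)^5$ is purely absolutely continuous.} Here we have used that the spectrum lies in $[-\lambda,\infty)$. It also comes within $\lambda$ of every $E\ge0$, so the statement is never empty.

The proof has three steps. The first is a deterministic inequality which expresses the slow decay of waves. The second uses it to show that a moment of order $p>1$ of the Green function is not dominated by rare samples. The third shows that singular spectrum would produce poles which force rare samples to dominate. Throughout, $p=10/7$, the symbols $\PP$ and $\EE$ refer to the disorder, and $C$ denotes constants that may change from line to line.

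We begin with the inequality, which is where the curvature enters. \emph{If $F$ takes values in a separable Hilbert space and $F,\nabla F,\nabla^2F\in L^p(\HH)$, then for all $k\ge0$}
\begin{equation}
\label{eq:lower}
\|(H_0-k^2)F\|_p\ge c\,(1+k^2)^{1/5}\|F\|_p .
\end{equation}
This defines the constant in Eq.~\eqref{eq:main}. No such bound holds for $p=2$, or in flat space. It reflects the known dependence of hyperbolic spectral theory on $p$~\cite{DST}.

By cutting off and smoothing, it suffices to treat smooth $F$ of compact support. We use the half-plane coordinate $w=x+iy$, with area element $dA=dx\,dy/y^2$. The distance $r$ from $w$ to $i$ obeys $2\cosh r=(1+|w|^2)/y$ and $y\le e^r$. Put $s=\frac12-ik$. The free outgoing Green function is the Legendre function $Q_{s-1}(\cosh r)/2\pi$~\cite{Borthwick}, that is,
\begin{align}
G_k(r)&=\frac1{2\pi}\int_r^\infty\!\!\frac{e^{ikt}\,dt}{\sqrt{2\cosh t-2\cosh r}}=e^{-sr}J(r),\\
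J(r)&=\frac1{2\pi}\int_0^\infty\!\!\frac{e^{ikt}\,dt}{\sqrt{(e^t-1)(1-e^{-2r-t})}} .
\end{align}
The Fourier integral of a positive decreasing amplitude bounded by $M(e^t-1)^{-1/2}$ is at most $M\min(\pi,4k^{-1/2})$ in modulus. The second bound follows on splitting at $t=1/k$ and integrating the tail by parts. Both $J(\infty)$ and $J(r)-J(\infty)$ have this form, so
\begin{equation}
\label{eq:J}
|J(\infty)|\le\frac{C}{\sqrt{1+k}},\quad
|J(r)-J(\infty)|\le\frac{CM(r)}{\sqrt{1+k}},
\end{equation}
with $M(r)=(1-e^{-2r})^{-1/2}-1$.

We now subtract a plane wave which cancels the tail of $G_k$ in the direction $w\to\infty$,
\begin{equation}
L(w)=G_k(r)-J(\infty)\,(y/|w|^2)^s .
\end{equation}
Since $y/|w|^2=\mathrm{Im}(-1/w)$, the subtracted term solves the free equation everywhere, and $L$ is still a fundamental solution. With $\Phi=(H_0-k^2)F$, the isometries $w\mapsto x_0+y_0w$ then give
\begin{equation}
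F(x_0+iy_0)=\int dA\,L(w)\,\Phi(x_0+y_0w).
\end{equation}
At fixed $w$, the last factor has $L^p$ norm $y^{1/p}\|\Phi\|_p$ as a function of $x_0+iy_0$. Minkowski's inequality yields
\begin{equation}
\label{eq:mink}
\|F\|_p\le\|\Phi\|_p\int dA\,|L(w)|\,y^{7/10}.
\end{equation}
To bound $L$, note that $e^r=(1+\epsilon)|w|^2/y$, where $\epsilon=(1-ye^{-r})/|w|^2$ lies in $[0,|w|^{-2}]$. Also $|(1+\epsilon)^{-s}-1|\le\min(2,|s|\epsilon)$. Equation~\eqref{eq:J} therefore gives
\begin{equation}
|L|\le\frac{C}{\sqrt{1+k}}\Big[e^{-r/2}M(r)+\frac{\sqrt y}{|w|}\min\Big(2,\frac{|s|}{|w|^2}\Big)\Big].
\end{equation}
In Eq.~\eqref{eq:mink}, the first term in brackets contributes at most $2\pi\int_0^\infty e^{r/5}M(r)\sinh r\,dr<\infty$. With $w=\varrho e^{i\alpha}$, the second contributes
\begin{equation}
\int_0^\pi\!\frac{d\alpha}{\sin^{4/5}\alpha}\int_0^\infty\!\frac{d\varrho}{\varrho^{4/5}}\min\Big(2,\frac{|s|}{\varrho^2}\Big)=C|s|^{1/10}.
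\end{equation}
The total is at most $C(1+k)^{-2/5}$, which proves Eq.~\eqref{eq:lower}.

We would like to apply this inequality to the disordered Green function. A statistically homogeneous field is not in $L^p(\HH)$, however, so it must first be cut into pieces. In hyperbolic space cutting is normally expensive, because boundaries are comparable to volumes. It becomes cheap if the field is dominated by rare events, since each event can be attributed to the impurities that caused it. This idea is due to Fr\k{a}czyk, who constructed ``entropy support maps'' for sparse sets~\cite{Fraczyk}. We prove the version we need using F\"ollmer's representation of relative entropy~\cite{Follmer}.

Write $0$ for the identity of $\Gamma$, and $f^g$ for the translate by $g\in\Gamma$ of a function $f$ of the disorder. \emph{Suppose that each $f_n$ is bounded above and away from zero, that $\EE f_n=1$, that $f_n\to0$ in probability, and that $|\log(f_n^g/f_n)|\le C_g$ for all $n$. Then, on an enlarged probability space, there are random probability distributions $\pi_n^g(\gamma)$ on $\Gamma$, covariant under translations, such that for every $g$}
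\begin{equation}
\label{eq:support}
\EE\big[f_n\,\|\pi_n^g-\pi_n^0\|_{\ell^1}\big]\to0 .
\end{equation}

To see this, realize the data of impurity $\gamma$ as a measurable function of $X_\gamma(1)$, where the $X_\gamma(t)$ are independent Brownian motions. We suppress the index $n$. It\^o's representation theorem gives an adapted process $a=(a_\gamma(t))$ with
\begin{equation}
f=\exp\Big(\sum_\gamma\int_0^1a_\gamma\,dX_\gamma-\tfrac12\|a\|^2\Big),
\end{equation}
where $\|a\|^2=\sum_\gamma\|a_\gamma\|^2$ and $\|a_\gamma\|^2=\int_0^1a_\gamma^2\,dt$. The two-sided bounds on $f$ ensure that $\EE\|a\|^2<\infty$. Let $a^g$ be the translated process, which represents $f^g$. By Girsanov's theorem, the processes $\tilde X_\gamma=X_\gamma-\int a_\gamma\,dt$ are independent Brownian motions under $\QQ=f\,\PP$. Since $\log(f/f^g)=\int(a-a^g)\cdot d\tilde X+\frac12\|a-a^g\|^2$, we have
\begin{equation}
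\label{eq:entropy}
\EE_\QQ\|a-a^g\|^2=2\,\EE_\QQ\log(f/f^g)\le2C_g .
\end{equation}
On the other hand, $\|a\|$ itself is large under $\QQ$. Indeed, $f^2e^{-\|a\|^2}$ is the stochastic exponential of $2a$, and has mean at most one. For fixed $M$, the variable $f\,\mathbf 1_{\|a\|\le M}$ is therefore bounded in $L^2(\PP)$. It tends to zero in probability, so its mean $\QQ(\|a\|\le M)$ tends to zero.

Now set $\pi^g(\gamma)=\|a^g_\gamma\|^2/\|a^g\|^2$, or $\pi^g=\delta_g$ if $a^g=0$. The Cauchy--Schwarz inequality gives
\begin{equation}
\|\pi^g-\pi^0\|_{\ell^1}\le\min\big(2,\ 4\|a-a^g\|/\|a\|\big).
\end{equation}
By Eq.~\eqref{eq:entropy}, the $\QQ$-average of the right side is at most $2\,\QQ(\|a\|\le M)+4\sqrt{2C_g}/M$. Sending $n\to\infty$ and then $M\to\infty$ proves Eq.~\eqref{eq:support}.

We can now take the second step. Fix $E\in I$, and let $z=E+i\eta$ with $0<\eta\le1$. The kernel $\tau(x)=T(x,\cdot)$ of $T=(H_0+1)^{-1}$ is a vector in $L^2(\HH)$ whose norm does not depend on $x$. Define the smoothed Green function
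\begin{equation}
F_\eta(x)=[(H-z)^{-1}T](x,\cdot),\qquad (H-z)F_\eta=\tau .
\end{equation}
We regard it as a vector-valued function of $x$, and write $|F_\eta(x)|$ for its $L^2$ norm in the second variable. At fixed $\eta$ it is continuous in $x$ and bounded uniformly in the disorder, because $(H-z)^{-1}$ equals $T$ times a bounded operator. Testing its equation against a smooth function supported in $\cD$ shows that $\|F_\eta\|_{L^p(\cD)}\ge1/C$, uniformly in $\eta$ and the disorder. We normalize it by its $p$th moment,
\begin{equation}
\Psi_\eta=F_\eta/N_\eta,\qquad N_\eta^p=\EE\int_\cD dA\,|F_\eta|^p .
\end{equation}
We claim that \emph{there are $\varepsilon>0$ and $\eta_n\to0$ such that $\Psi_n=\Psi_{\eta_n}$ obeys}
\begin{equation}
\label{eq:typical}
\PP\big(\|\Psi_n\|_{L^p(\cD)}\ge\varepsilon\big)\ge\varepsilon .
\end{equation}

Suppose instead that $\|\Psi_n\|_{L^p(\cD)}\to0$ in probability along some sequence $\eta_n\to0$. The lower bound on $F_\eta$ then forces $N_n\to\infty$. Let
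\begin{equation}
\mathcal E_n(\gamma)=\int_{\gamma\cD}dA\,\big(|\Psi_n|^p+|\nabla\Psi_n|^p\big).
\end{equation}
The interior elliptic estimate bounds the $L^p$ norm of $\nabla\Psi_n$ on a tile by those of $\Psi_n$ and $\nabla^2\Psi_n$ on a larger disk. It holds for vector-valued functions, since it follows from Green's formula with an integrable kernel. Hence $1\le\EE\,\mathcal E_n(\gamma)\le C$, while $\mathcal E_n(\gamma)\to0$ in probability. Pick $o\in\cD$ and put
\begin{equation}
\label{eq:f}
f_n=\frac1{Z_n}\sum_\gamma e^{-2d(o,\gamma o)}\mathcal E_n(\gamma),
\end{equation}
where $d$ is the hyperbolic distance and $Z_n$ makes $\EE f_n=1$. There are $O(e^r)$ tiles within distance $r$, so the weights are summable. It follows that $Z_n\le C$ and $f_n\to0$ in probability. Each $f_n$ is bounded above and away from zero, and the triangle inequality gives $C_g=2d(o,go)$. Thus Eq.~\eqref{eq:support} applies.

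Take a smooth partition of unity $\sum_g\kappa(g^{-1}x)=1$, with $\kappa\ge0$ of compact support, and define random cutoff functions
\begin{equation}
\chi_\gamma(x)=\sum_g\kappa(g^{-1}x)\,\pi_n^g(\gamma)^{1/p}.
\end{equation}
The vector $\chi(x)=(\chi_\gamma(x))_\gamma$ has $\ell^p$ norm at most one. On $\cD$ only finitely many $g$ contribute; let $\delta_n$ be the sum of $\|\pi_n^g-\pi_n^0\|_{\ell^1}$ over them. Since $|t^{1/p}-t'^{1/p}|^p\le|t-t'|$ for $t,t'\ge0$, on $\cD$ we have
\begin{equation}
\label{eq:cutoff}
\|\chi-(\pi_n^0)^{1/p}\|_{\ell^p}+\|\nabla\chi\|_{\ell^p}+\|\nabla^2\chi\|_{\ell^p}\le C\delta_n^{1/p}.
\end{equation}
Moreover $\EE[\delta_n\mathcal E_n(0)]\le C\,\EE[\delta_nf_n]\to0$.

For any family of fields $\Theta_\gamma(x)$ whose norms are covariant, translating each tile back to $\cD$ gives the mass-transport identity
\begin{equation}
\label{eq:transport}
\tn{\Theta}^p\equiv\EE\int_{\HH}dA\,|\Theta_0|^p=\EE\int_\cD dA\sum_\gamma|\Theta_\gamma|^p .
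\end{equation}
This shows that $\chi_0\Psi_n$, its gradient, and its Laplacian are almost surely in $L^p(\HH)$. Together with Eq.~\eqref{eq:cutoff}, it also gives $\tn{\chi\Psi_n}\to1$. Now
\begin{multline}
(H_0-E_+)(\chi\Psi_n)=(i\eta_n-E_--V)\chi\Psi_n\\
+\chi\tau/N_n-2\nabla\chi\cdot\nabla\Psi_n-(\nabla^2\chi)\Psi_n ,
\end{multline}
and each term on the second line tends to zero in the norm~\eqref{eq:transport}. We apply Eq.~\eqref{eq:lower} to $\chi_0\Psi_n$ in each sample, average the $p$th powers, and let $n\to\infty$. The result is $c(1+E_+)^{1/5}\le\lambda+E_-$, contradicting $E\in I$. This proves Eq.~\eqref{eq:typical}.

The third step uses three standard facts, valid for bounded potentials. (i) For almost every $E$ and every disk $Y$, the operators $\mathbf 1_Y(H-E-i\eta)^{-1}\mathbf 1_Y$ converge in norm to a compact operator $K$ as $\eta\to0$. This is the boundary-value theorem for resolvents sandwiched between Hilbert--Schmidt operators~\cite{Yafaev}, which applies because $\mathbf 1_Y\mathbf 1_J(H)$ is Hilbert--Schmidt for bounded intervals $J$. When these limits exist we call the sample \emph{regular} at $E$. (ii) For bounded $U\ge0$ and a set $Z$ of measure zero, $\mathbf 1_Z(H+tU)\,U^{1/2}=0$ for almost every $t$. This is spectral averaging~\cite{Averaging}. (iii) A nonzero solution of the Schr\"odinger equation on a disk cannot vanish on an open subset~\cite{Aronszajn}.

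Write $U_\gamma(x)=u_1(\gamma^{-1}x)$. In a regular sample, call impurity $\gamma$ \emph{resonant} if
\begin{equation}
\label{eq:resonant}
1+(t-\xi_{\gamma1})KU_\gamma
\end{equation}
fails to be invertible for some $t\in[-1,1]$. In words, retuning one coupling can place a pole of the Green function exactly at $E$. The choice of $Y\supset\gamma B$ is immaterial, since $KU_\gamma$ and $U_\gamma^{1/2}KU_\gamma^{1/2}$ have the same nonzero eigenvalues. By (i) and Fubini's theorem, at almost every $E\in I$ almost every sample is regular. We claim that \emph{at such an energy, almost surely no impurity is resonant.}

Suppose otherwise. By ergodicity, some impurity is then resonant almost surely. Choose a finite set $\Lambda\ni0$ which contains a resonant impurity with probability at least $1-\varepsilon/2$. Let $Y_0=\bigcup_{\gamma\in\Lambda}\gamma B$, and take open disks with $Y_0\Subset Y\Subset Y'$. We resample all the $\xi_{\gamma m}$ with $\gamma\in\Lambda$, and call their new values $\theta$. These range over a cube which is compact in the product topology. The change of potential $\delta V_\theta$ vanishes outside $Y_0$ and is continuous in $\theta$ in the supremum norm.

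With probability at least $1-\varepsilon/2$, the sample is regular, almost all of its resamplings are regular, and a set of resamplings of positive measure has a resonant impurity in $\Lambda$. Combining this with Eq.~\eqref{eq:typical} and Markov's inequality, we find a constant $C$ such that, with probability at least $\varepsilon/4$ for each $n$, these properties hold together with
\begin{gather}
\|\Psi_n\|_{L^p(\cD)}\ge\varepsilon,\qquad \|\Psi_n\|_{L^p(Y')}\le C,\nonumber\\
\EE_\theta\|\Psi_n^\theta\|^p_{L^p(Y)}\le C.\label{eq:good}
\end{gather}
Here $\Psi_n^\theta$ is the field in the resampled potential. Some sample therefore has all these properties for infinitely many $n$. We fix that sample and that subsequence.

Choose $x_n\in\cD$ with $|\Psi_n(x_n)|\ge1/C$. There are unit vectors $\hat e_n$ such that the scalar functions $b_n=N_n^{-1}(H-z_n)^{-1}T\hat e_n$ satisfy $b_n(x_n)=|\Psi_n(x_n)|$. They also obey $|b_n|\le|\Psi_n|$ and $|\nabla^2b_n|\le C(|b_n|+1)$. Hence they are bounded in $W^{2,p}(Y)$, which embeds compactly in the continuous functions because $p>1$. A subsequence converges uniformly on $Y$ to a function $b$ which does not vanish identically on $\cD$.

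Define $\cA(\theta)=1+K\delta V_\theta$ on $L^2(Y)$. If the resampled system is regular, with boundary value $K_\theta$, the resolvent identity shows that $\cA(\theta)$ has inverse $1-K_\theta\delta V_\theta$ and that $\cA(\theta)K_\theta=K$. It also shows that $N_n^{-1}(H+\delta V_\theta-z_n)^{-1}T\hat e_n$ converges in $L^2(Y)$ to $\cA(\theta)^{-1}b$. These functions are bounded pointwise by $|\Psi_n^\theta|$, so Eq.~\eqref{eq:good} and Fatou's lemma give
\begin{equation}
\label{eq:fatou}
\EE_\theta\|\cA(\theta)^{-1}b\|_{L^p(Y)}^p<\infty .
\end{equation}

Some $\gamma\in\Lambda$ is resonant for a set of $\theta$ of positive measure. Put $U=U_\gamma$ and write $\theta=(t,\hat\theta)$, where $t$ is the coupling of $U$. We have
\begin{equation}
\cA(t_*,\hat\theta)=\cA(t,\hat\theta)\,[1+(t_*-t)K_\theta U].
\end{equation}
Thus, for a set of $\hat\theta$ of positive measure, $\cA(t_*,\hat\theta)$ has a nontrivial kernel at some $t_*\in[-1,1]$. For almost every $\hat\theta$, the function $t\mapsto\cA(t,\hat\theta)^{-1}b$ is meromorphic by the analytic Fredholm theorem. By Eq.~\eqref{eq:fatou} it has no pole in $[-1,1]$, since $|t-t_*|^{-p}$ is not integrable. Letting $t\to t_*$ shows that $b$ lies in the range of $\cA(t_*,\hat\theta)$. Consequently, for some integer $\nu\ge1$, the set
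\begin{equation}
\mathcal S=\{\theta:\ \dim\ker\cA(\theta)=\nu,\ \ b\in\mathrm{Ran}\,\cA(\theta)\}
\end{equation}
projects onto a set of $\hat\theta$ of positive measure.

On $\mathcal S$, a resonant state exists but the wave $b$ fails to excite it. We now show that this cannot persist under all changes of shape, in the spirit of the golden-rule instability of embedded eigenvalues~\cite{Golden}.

The conditions $\dim\ker\cA\ge\nu$ and ``$\cA\phi=b$ for some $\|\phi\|\le M$'' are both closed, so $\mathcal S$ is a countable union of compact sets. One of these has a projection of positive measure, and in it we select the smallest $t$ over each $\hat\theta$. By Lusin's theorem this selection is continuous on a compact set of positive measure. By Fubini's theorem, almost no point of that set is isolated along any coordinate line. We can therefore fix $\theta\in\mathcal S$ with the following property: for every coordinate other than $t$, there are points $\theta'\ne\theta$ of $\mathcal S$ which converge to $\theta$ and differ from it only in $t$ and that coordinate.

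The kernel of $\cA(\theta)$ contains a real function $\psi\ne0$. Indeed, if $\psi$ is any null vector and $\zeta=\delta V_\theta\psi$, then $K\zeta=-\psi$ and $\langle\zeta,K\zeta\rangle$ is real. Since $\mathrm{Im}\,K\ge0$, this forces $K^*\zeta=K\zeta$. Since $K$ equals its transpose, $\bar\psi$ is also a null vector. The function $\psi$ solves $(H+\delta V_\theta-E)\psi=0$ on $Y$, so $\int U\psi^2>0$ by (iii). Adding a multiple of $\psi$ to a solution of $\cA(\theta)\phi=b$, we can arrange that
\begin{equation}
\label{eq:phi}
\cA(\theta)\phi=b,\qquad\int U\psi\phi=0 .
\end{equation}
Both $\psi$ and $\phi$ are continuous on $Y$ by elliptic regularity.

For $\theta'\in\mathcal S$, $\psi'\in\ker\cA(\theta')$, and any $\zeta\in L^2(Y)$, the symmetry of $K$ gives
\begin{equation}
\label{eq:pair}
\int\delta V_{\theta'}\psi'\,\cA(\theta)\zeta=\int(\delta V_{\theta'}-\delta V_\theta)\,\psi'\zeta .
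\end{equation}
The same identity with $\theta$ replaced by $\theta'$ shows that $\int\delta V_{\theta'}\psi'\,b=0$, because $b\in\mathrm{Ran}\,\cA(\theta')$. Hence Eq.~\eqref{eq:pair} vanishes for both $\zeta=\psi$ and $\zeta=\phi$.

Now let $\theta'\to\theta$, varying only $t$ and the coupling of one other shape $u$. Along a subsequence, $(\delta V_{\theta'}-\delta V_\theta)/|\theta'-\theta|$ converges to $\alpha U+\beta u$, with $\alpha^2+\beta^2=1$. Since $K$ is compact, orthonormal bases of $\ker\cA(\theta')$ converge along a further subsequence to $\nu$ orthonormal vectors in $\ker\cA(\theta)$. These form a basis, so we may choose $\psi'\to\psi$. We obtain
\begin{equation}
\int(\alpha U+\beta u)\psi^2=0=\int(\alpha U+\beta u)\psi\phi .
\end{equation}
The first equality forces $\beta\ne0$. The second, with Eq.~\eqref{eq:phi}, then gives $\int u\psi\phi=0$. Thus $\psi\phi$ is orthogonal to every shape of every impurity in $\Lambda$, and by completeness it vanishes on $Y_0$. By (iii), $\phi=0$ on $Y_0$. But then $\delta V_\theta\phi=0$, and so $b=\phi=0$ on $\cD$. This contradiction proves the claim.

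The main result follows quickly. By Fubini's theorem, for almost every sample there is a null set $Z$ such that at all $E\in I\setminus Z$ the sample is regular and has no resonant impurity. Fix $\gamma$ and let $H_t=H+(t-\xi_{\gamma1})U_\gamma$, with $t\in[-1,1]$. For $E\in I\setminus Z$, the operator~\eqref{eq:resonant} is invertible, so $U_\gamma^{1/2}(H_t-z)^{-1}U_\gamma^{1/2}$ has a finite boundary value. A singular measure is carried by the energies where its Borel transform diverges. Within $I$, the singular spectral measure of any vector $U_\gamma^{1/2}\zeta$ is therefore carried by $Z$, and by (ii) it vanishes for almost every $t$. When $t$ is drawn from the law of $\xi_{\gamma1}$, the operator $H_t$ has the same distribution as $H$. Finally, the vectors $U_\gamma^{1/2}\zeta$, for all $\gamma$ and $\zeta$, span a dense subspace of $L^2(\HH)$. This completes the proof of Eq.~\eqref{eq:main}.

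The same reasoning applies on lattices, where ordinary site disorder is enough. Consider an infinite Cayley graph of degree $q$ with adjacency operator $A$. Let $\mathcal N(S)$ be the set of sites with a neighbor in $S$, and let $h=\inf|\mathcal N(S)|/|S|$ over finite nonempty sets. Take $H=A+V$, where the site energies $v_x$ are independent, with any common density $\rho$ supported in $[-\lambda,\lambda]$. \emph{Then almost surely $H$ has no singular spectrum in the window}
\begin{equation}
\label{eq:lattice}
|E|<2h-q-\lambda .
\end{equation}

Here we take $p=1$. The first step is a known expander inequality~\cite{Berinde}. We sum
\begin{equation}
|(AF)(y)|\ge2\max_{x\sim y}|F(x)|-\sum_{x\sim y}|F(x)|
\end{equation}
over $y$. The maxima add up to $\int_0^\infty|\mathcal N(\{|F|>t\})|\,dt\ge h\|F\|_1$. Hence $\|(A-E)F\|_1\ge(2h-q-|E|)\|F\|_1$.

For the second step, let $F(x)=G(x,\cdot\,;z)$ be a row of the resolvent. Its norm is at least $\|H-z\|^{-1}$. Put $N=\EE|F(0)|$ and $\Psi=F/N$, and suppose that $|\Psi(0)|\to0$ in probability along a sequence $\eta\to0$. Then $N\to\infty$, and Eq.~\eqref{eq:support} applies to $f\propto\sum_x(2q)^{-d(0,x)}|\Psi(x)|$, with $d$ the graph distance. Applying the expander inequality to $x\mapsto\pi^x(0)\Psi(x)$ and using mass transport gives
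\begin{multline}
2h-q-|E|\le\lambda+\eta+N^{-1}\\
+\sum_{y\sim0}\EE\big[|\Psi(y)|\,\|\pi^y-\pi^0\|_{\ell^1}\big].
\end{multline}
The last sum tends to zero because $|\Psi(y)|\le Cf$. This contradicts Eq.~\eqref{eq:lattice}, so $|\Psi(0)|$ does not tend to zero in probability.

For the third step, write $G(x,x)=(v_x-\Sigma_x)^{-1}$, where $\Sigma_x(z)$ does not depend on $v_x$. The Ward identity gives
\begin{equation}
|F(x)|=\frac{\sqrt{\mathrm{Im}\,\Sigma_x/\eta}}{|v_x-\Sigma_x|}.
\end{equation}
No $G(x,y;z)$ vanishes identically, since its leading term at large $z$ counts shortest paths. We may therefore discard a null set of energies and assume that all $G(x,y;E+i0)$ are almost surely finite and nonzero. Let $\mathcal L$ be the set of real $t$ with $\int\rho(v)\,dv/|v-t|=\infty$. It contains every Lebesgue point at which $\rho>0$, and so has full $\rho$-measure. Call $x$ resonant if $\Sigma_x(E+i0)\in\mathcal L$.

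On this event, $\int\rho(v)\,dv/|v-\Sigma_x(z)|\to\infty$ by Fatou's lemma. Since $\EE|\Psi(x)|=1$, the prefactor $N^{-1}\sqrt{\mathrm{Im}\,\Sigma_x/\eta}$ must tend to zero in probability there, and so does $|\Psi(x)|$. Resampling the energy of another site $y$ gives
\begin{equation}
\Psi'(x)-\Psi(x)=(v_y-v_y')\,G'(x,y)\,\Psi(y).
\end{equation}
Hence $|\Psi(y)|\to0$ in probability when $x$ is resonant in both samples. For almost every sample in which $x$ is resonant, it remains so after resampling with positive conditional probability. Thus $|\Psi(y)|\to0$ in probability on the whole event that $x$ is resonant, for every $y$.

If these events had positive probability, their union over $x$ would have probability one by ergodicity, contradicting the second step. So, almost surely, $x$ is resonant only on a null set of energies in the window. For $v_x\in\mathcal L$, the singular spectral measure of $\delta_x$ in the window is carried by this set and by the null set where $\Sigma_x(E+i0)$ does not exist. Neither depends on $v_x$, and spectral averaging proves Eq.~\eqref{eq:lattice}.

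Consider now the lattice $\{4,q\}$, with $q\ge5$ squares at each vertex. It is the Cayley graph of the reflection group of a right-angled $q$-gon. On a hyperbolic tiling $\{n,q\}$, the number of edges leaving a finite set of sites is at least $(q-2)\sqrt{1-4/[(n-2)(q-2)]}$ times its size~\cite{HJL}. The diagonals of the squares turn each sublattice of $\{4,q\}$ into a $\{q,q\}$ tiling, for which this constant is $\iota=\sqrt{q(q-4)}$.

To bound $h$, it suffices to take $S$ in one sublattice. At least $(q+\iota)|S|/2$ squares then touch $S$. The other diagonal of each such square has both ends in $\mathcal N(S)$, which contains at most $(q-\iota)|\mathcal N(S)|/2$ diagonals. Therefore $h\ge(q+\iota)/(q-\iota)$, or
\begin{equation}
2h-q\ge\sqrt{q(q-4)}-2 .
\end{equation}
If $\iota'$ is the edge-isoperimetric constant of $\{4,q\}$ itself, Mohar's inequality~\cite{Mohar} gives $\|A\|^2\le q^2-\iota'^2\le6q-8$. The entire spectrum is thus purely absolutely continuous whenever
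\begin{equation}
2\lambda<\sqrt{q(q-4)}-2-\sqrt{6q-8},
\end{equation}
and the right side is positive for all $q\ge13$.

For smaller $q$ we should check that the window contains some spectrum. It does whenever $2\lambda<\iota-2$, because zero is in the spectrum of $A$. To see this, let $\Gamma'$ be the word-hyperbolic group of orientation-preserving symmetries that preserve the sublattices. Let $P_{\rm e}$ and $P_{\rm o}$ be the averages over the stabilizers of an even and an odd site. The off-diagonal block of $A$ is right multiplication by an element of $P_{\rm e}\,\mathbb C\Gamma'P_{\rm o}$. If $A$ were invertible, polar decomposition would make these two projections equivalent in the reduced group $C^*$-algebra. For word-hyperbolic groups, the sum of coefficients over a conjugacy class induces a homomorphism on the $K_0$ group of that algebra~\cite{Puschnigg}, and so agrees on equivalent projections. But the class of a rotation by $2\pi/q$ about an even site gives $1/q$ for $P_{\rm e}$ and zero for $P_{\rm o}$.

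On $\{4,5\}$ we thus obtain nonempty, purely absolutely continuous spectrum in an explicit interval, for every density with $\lambda<(\sqrt5-2)/2$. This includes uniform disorder, for which Ref.~\cite{Becker} gives a set of positive measure. That work also reaches stronger disorder and products with $\mathbb Z^d$, which we do not treat.

To conclude, we have shown that the suppression of localization by negative curvature survives beyond perturbation theory. Restoring units, the model~\eqref{eq:model} has no localized state at any energy if $\lambda<c\hbar^2/(4mR^2)$, and no value of $\lambda$ localizes the whole spectrum. In dynamical terms, every wave packet with energies in $I$ eventually leaves any bounded region $Y$. If the packet $\zeta$ has a spectral density bounded by $M$ and supported in a compact interval $J\subset I$, Plancherel's theorem gives more:
\begin{equation}
\int_{-\infty}^\infty\! dt\,\|\mathbf 1_Ye^{-iHt}\zeta\|^2\le2\pi M\,\|\mathbf 1_Y\mathbf 1_J(H)\|_{\rm HS}^2<\infty .
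\end{equation}
Such packets are dense among those with energies in $I$. Their finite dwell time is an exact quantum counterpart of the convergent return integral of Ref.~\cite{Curtis}.

Several questions remain open. Our thresholds use only the largest value of $|V|$ and are unlikely to be sharp. Taking $p$ closer to $2$ lowers the exponent in $(\lambda/c)^5$ to any number above $4$, at the cost of a smaller $c$. Even so, the proof does not reach the diffusive regime, in which the mean free path is much shorter than $R$ and a metal is still expected~\cite{Curtis,Altland}. In the continuum we also need random shapes in the third step, so impurities with a single random amplitude are not covered.

Finally, the lattice result bears on hyperbolic networks of superconducting resonators and electrical circuits~\cite{Kollar,Lenggenhager}. For the infinite lattice, Eq.~\eqref{eq:lattice} gives a disorder tolerance that depends only on the connectivity and on the largest on-site detuning. It could therefore serve as a benchmark for such devices without a measurement of the detuning distribution.

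\end{document}
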